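# The logarithmic Lipman–Zariski problem without log canonicity, and Faber's question on free divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a normal complex space and $D$ a reduced divisor such that $T_X(-\log D)$ is locally free. Bergner proved, for quasi-projective $X$, that $(X,D)$ is toroidal if it is log canonical or if its logarithmic 1-forms are generated by closed forms. We replace both hypotheses by a necessary and sufficient condition in low codimension: $(X,D)$ is toroidal if and only if $D$ is seminormal in codimension one and $X\setminus D$ is smooth in codimension two. This follows from a structure theorem that assumes nothing about the singularities of $X\setminus D$. For smooth $X$ we obtain a positive answer to a question of Faber: a free divisor with normal crossings in codimension one has normal crossings everywhere.

## 1. Introduction

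A *pair* $(X,D)$ consists of a normal complex space $X$ of pure dimension $n$ and a reduced Weil divisor $D$, possibly zero. We write $\Theta=T_X(-\log D)$ for the sheaf of vector fields preserving the ideal of $D$. It is reflexive, with dual $\Omega_X^{[1]}(\log D)$.

The pair is *toroidal* at a point if its germ there is analytically isomorphic to a germ of $(F,\partial F)$, where $F$ is a normal toric variety and $\partial F$ is the complement of the open orbit. A space has a property *in codimension $k$* if it has it outside an analytic subset of codimension greater than $k$ in that space.

If $(X,D)$ is toroidal, then $\Theta$ is locally free. The logarithmic Lipman–Zariski problem asks when the converse holds.

### 1.1. Previously known results

**General pairs.** The best result I know of is Bergner's [Ber, Theorem 1.4]. Let $X$ be quasi-projective and $\Theta$ locally free. Then $(X,D)$ is toroidal in each of two cases:

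- $\Omega_X^{[1]}(\log D)$ is locally generated by closed forms;
- $D=\lfloor\Delta\rfloor$ for a boundary $\Delta$ such that $(X,\Delta)$ is log canonical (lc).

If $(X,\Delta)$ is dlt, then $X$ is smooth and $D$ is snc.

**The case $D=0$.** This is the classical Lipman–Zariski problem. Smoothness is known in the following cases, among others:

- $X$ is smooth in codimension two (Flenner [Fle], after van Straten–Steenbrink [vSS]);
- $X$ is an lc variety (Druel [Dru], Graf–Kovács [GK]);
- $X$ is a local complete intersection variety (Källström [Käl]);
- $T_X$ has local frames of commuting vector fields (Jörder [Jör]).

A singular normal surface with free tangent sheaf was proposed in a preprint of OpenAI in September 2026; see the account in [Cor]. Nothing below depends on that construction.

**The case of smooth $X$.** Here $D$ is called a *free divisor* if $\Theta$ is locally free [Sai]. Faber asked whether a free divisor with normal crossings in codimension one has normal crossings ([Fab, Question 5]; stated as a conjecture in [Lia, Conjecture 3.6]). This was proved when $D$ has smooth normalization (Granger–Schulze [GS, Theorem 1.8]; see also [Fab]) and when $D$ is quasihomogeneous (Liao–Schulze [LS]). To my knowledge the general case has remained open.

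### 1.2. New results

A reduced complex space is *seminormal* if every continuous function germ that is holomorphic on the regular locus is holomorphic. Smooth points and normal crossing points are seminormal.

**Theorem A.** *A pair $(X,D)$ is toroidal if and only if*

- (a) *$T_X(-\log D)$ is locally free;*
- (b) *$D$ is seminormal in codimension one;*
- (c) *$X\setminus D$ is smooth in codimension two.*

*More precisely, if* (a) *and* (b) *hold, then the non-toroidal locus is the closure of $\operatorname{Sing}(X\setminus D)$, and it is empty or of pure codimension two in $X$.*

Apart from normality, nothing is assumed about the singularities of $X$ along $D$. Condition (b) concerns only the abstract space $D$, and $X$ need not be algebraic. Each of Bergner's hypotheses implies (b) and (c); see §7.2.

The Whitney umbrella in $\mathbb C^3$ shows that (a) cannot be omitted, and the plane cusp shows the same for (b). By the last assertion of the theorem, (c) can be omitted if and only if the classical Lipman–Zariski conjecture is true.

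The next theorem describes all germs satisfying (a) and (b), whether or not (c) holds. A function on the regular part of $D$ is *weakly holomorphic* if it extends holomorphically to the normalization of $D$.

**Theorem B.** *For a germ of a pair $(X,D,p)$ the following are equivalent.*

1. *$\Theta$ is free and $D$ is seminormal in codimension one.*
2. *$\Theta$ is free and the residues of all logarithmic 1-forms are weakly holomorphic.*
3. *The germ is isomorphic to a germ of a pair, again denoted $(X,D)$, with a surjective holomorphic map $\pi:X\to Y$ such that:*
   - *$Y$ is normal and $T_Y$ is free;*
   - *$\pi^{-1}(Y_{\rm sing})$ has codimension at least two in $X$;*
   - *over $Y_{\rm reg}$ the pair is an associated bundle $P\times^T(F,\partial F)$, where $F$ is an affine toric variety with torus $T$, and $P\to Y_{\rm reg}$ is a principal $T$-bundle with a holomorphic connection.*

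*In this case every intersection of branches of $D$ at $p$ is normal. One can take for $Y$ the intersection of all the branches, with $\pi$ a retraction, and the non-toroidal locus is then $\pi^{-1}(Y_{\rm sing})$.*

If $p\notin D$, the empty intersection is $Y=X$.

**Theorem C.** *A free divisor in a complex manifold that has normal crossings in codimension one has normal crossings.*

By [GS, Theorem 1.6], this gives an algebraic characterization: *a reduced hypersurface $D$ has normal crossings if and only if it is free and its Jacobian ideal in $\mathcal O_D$ is radical.*

In the global case, condition (c) is automatic.

**Theorem D.** *Let $X$ be a normal complete complex variety and $D$ a reduced divisor that is seminormal in codimension one. Suppose $T_X(-\log D)$ is trivial. Then $(X,D)$ is toroidal, and $X\setminus D$ is a semi-abelian variety whose translation action extends to $X$.*

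This was known for projective snc pairs [Win] and projective lc pairs [Ber, Corollary 1.5].

### 1.3. Method

The main new step is Proposition 4.2. The residues along a branch $E$ define a logarithmic vector field with coefficients in the normalization of $E$. Freezing these coefficients at $p$ gives an honest vector field whose semisimple part splits the filtration by order of vanishing along $E$. This forces $E$ to be normal and produces a circle action fixing $E$.

Jordan decomposition of derivations is a classical tool, going back to K. Saito and Scheja–Wiebe. The idea of integrating logarithmic vector fields to circle actions, and then averaging, linearizing and globalizing them, is taken from [Ber, §§5–6]. There the actions come from closed forms or from a resolution of an lc pair. We do not use Bergner's theorems.

## 2. Conventions and quoted results

Let $X^\circ$ be the complement of $X_{\rm sing}\cup D_{\rm sing}$ in $X$. Near a point of $D\cap X^\circ$, choose coordinates with $D=\{z=0\}$. A logarithmic 1-form is then $\omega=f\,dz/z+\alpha$ with $f,\alpha$ holomorphic, and its residue is
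$$\operatorname{res}\omega=f|_D=\omega(z\partial_z)|_D.$$
A *branch* of $D$ at $p$ is an irreducible component of the analytic germ.

We use the following results.

**(Q1)** [Kau, Ros] A holomorphic vector field on a reduced complex space has a local flow. If it does not vanish at $p$, then $(X,p)\cong(X',p)\times(\mathbb C,0)$ in such a way that the field is $\partial_t$ on the second factor.

**(Q2)** [Sei] A derivation of a Noetherian domain containing $\mathbb Q$, extended to the fraction field, preserves the integral closure.

**(Q3)** (Chevalley's lemma [Che, Lemma 7].) In a complete Noetherian local ring, a decreasing sequence of ideals with intersection zero is eventually contained in each power of the maximal ideal.

**(Q4)** [Fle] A normal complex space with locally free tangent sheaf whose singular locus has codimension at least three is smooth. (For the underlying extension theorem in the analytic setting, see also [Gra, Theorem 1].)

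**(Q5)** [Jör, Theorem 1.1] A normal complex space whose tangent sheaf locally has a frame of pairwise commuting vector fields is smooth.

Theorems B and C use only (Q1)–(Q3). We also use the standard facts that an analytic local ring is normal if and only if its completion is, and that the normalization of an analytic local domain is local and finite over it.

For a toric variety $F$ with torus $T$, the sheaf $T_F(-\log\partial F)$ is freely generated by $\operatorname{Lie}T$. The boundary $\partial F$ has normal components and has normal crossings in codimension one. Near any point, the intersection of the boundary components through that point is its $T$-orbit.

## 3. Seminormality and residues

This section does not use freeness.

**Lemma 3.1.** *If $D$ is seminormal in codimension one, then the residue of every logarithmic 1-form $\omega$ is weakly holomorphic.*

*Proof.* Let $\nu:\widetilde D\to D$ be the normalization and put $\Sigma=D\setminus X^\circ$. Since $\widetilde D$ is normal, it suffices to extend the residue over the points above a general point $x$ of each $(n-2)$-dimensional component $W$ of $\Sigma$.

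Near such a point, $D$ is seminormal and $\Sigma=W$ is smooth. The germ of $\widetilde D$ along $\nu^{-1}(x)$ is a disjoint union of smooth germs $\widetilde E_1,\dots,\widetilde E_s$, which normalize the branches $E_1,\dots,E_s$. The reduced preimage $W_a\subset\widetilde E_a$ of $W$ is a smooth hypersurface mapping isomorphically onto $W$. By symmetry we need only treat $E=E_1$.

Consider the function that is a reduced equation of $W_1$ on $\widetilde E_1$ and is zero on the other $\widetilde E_a$. It descends to a continuous function on $D$, which is holomorphic by seminormality. Extend it to $g_1\in\mathcal O_{X,x}$. Choose $g_2,\dots,g_{n-1}\in\mathcal O_{X,x}$ restricting to coordinates on $W$. Then $g_1,\dots,g_{n-1}$ pull back to coordinates on $\widetilde E_1$. Hence $E\cong\widetilde E_1$ is smooth, with these coordinates.

The $n$-form $\eta=\omega\wedge dg_1\wedge\dots\wedge dg_{n-1}$ on $X^\circ$ has at most simple poles along $D$. Its Poincaré residue on $E_a$ is
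$$\operatorname{res}_{E_a}(\omega)\,(dg_1\wedge\dots\wedge dg_{n-1})|_{E_a}.$$
This vanishes for $a\ne1$, because $g_1|_{E_a}=0$. So $\eta$ is a section of $\omega_X(E)=\mathcal Hom(\mathcal I_E,\omega_X)$.

Embed $X$ locally with codimension $c$ in a manifold $V$. The sequence $0\to\mathcal I_E\to\mathcal O_X\to\mathcal O_E\to0$ gives the adjunction map
$$\omega_X(E)=\mathcal Ext_V^c(\mathcal I_E,\omega_V)\longrightarrow \mathcal Ext_V^{c+1}(\mathcal O_E,\omega_V)=\Omega_E^{n-1}.$$
On $X^\circ$ this map is the Poincaré residue, up to sign. Therefore $\operatorname{res}_E(\omega)\,dg_1\wedge\dots\wedge dg_{n-1}$ is holomorphic on $E$, and so is $\operatorname{res}_E\omega$. ∎

## 4. Euler fields

Let $E$ be an irreducible component of $D$, and let $v=\operatorname{ord}_E$. Suppose $\Theta$ has a frame $\xi_1,\dots,\xi_n$, with dual frame $\omega_1,\dots,\omega_n$. Put $\rho_j=\operatorname{res}_E\omega_j$.

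For a nonzero meromorphic function $f$, the form $df/f=\sum_j(\xi_jf/f)\,\omega_j$ is logarithmic at a general point of $E$. Taking residues gives
$$\sum_j\rho_j\cdot\frac{\xi_jf}{f}\Big|_E=v(f).\tag{4.1}$$

We call a section $\theta$ of $\Theta$ an *Euler field along $E$* if $\theta\equiv z\partial_z \bmod z\Theta$ at each point of $E\cap X^\circ$, in coordinates as in §2. Equivalently, $\omega(\theta)|_E=\operatorname{res}_E\omega$ for all $\omega$. So the notion is independent of coordinates, and
$$\sum_j a_j\xi_j\text{ is an Euler field along }E\iff a_j|_E=\rho_j\text{ for all }j.\tag{4.2}$$

An Euler field $\theta$ satisfies
$$\frac{\theta f}{f}\Big|_E=v(f),\qquad [\theta,\Theta]\subset\mathcal I_E\,\Theta.\tag{4.3}$$
The first formula is (4.1). For the second, note that along $E\cap X^\circ$ both $[z\partial_z,\Theta]$ and $[z\Theta,\Theta]$ lie in $z\Theta$. So for any $\zeta\in\Theta$, the coefficients of $[\theta,\zeta]$ in the frame vanish on $E$.

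For the rest of this section we work at a point $p$ where $\Theta$ is free, and $E$ is a branch at $p$. Let $(R,\mathfrak m)=\mathcal O_{X,p}$, and set
$$I_k=\{f\in R: v(f)\ge k\},\qquad I=I_1,\qquad S=R/I.$$
Logarithmic vector fields preserve each $I_k$.

**Lemma 4.1.** *For every $b$ there is a $k$ with $I_k\subset\mathfrak m^b$.*

*Proof.* Choose a prime $Q$ of the domain $\widehat R$ lying over $I$. Since $I_k\subset I^kR_I$, we have $I_k\widehat R\subset Q^k\widehat R_Q$. Krull's intersection theorem gives $\bigcap_k I_k\widehat R=0$. Now apply (Q3) and intersect with $R$. ∎

**Proposition 4.2.** *Suppose the $\rho_j$ lie in the normalization $\widetilde S$ of $S$. Then $E$ is normal at $p$, and there is an Euler field along $E$ at $p$.*

*Proof.* By (4.2), the second assertion follows from the first.

*Step 0: reduction.* Suppose some logarithmic vector field does not vanish at $p$. By (Q1), $(X,D,E)\cong(X',D',E')\times(\mathbb C,0)$. Then $\Theta=\mathcal O_X\partial_t\oplus\mathrm{pr}^*T_{X'}(-\log D')$, so $T_{X'}(-\log D')$ is free. Pulling back forms shows that residues along $E'$ are weakly holomorphic. By induction on $n$, the branch $E'$ is normal, and so is $E$.

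We may therefore assume that $\xi_j\mathfrak m\subset\mathfrak m$ for all $j$.

Let $\mathfrak n$ be the maximal ideal of $\widetilde S$. By (Q2), each $\xi_j$ acts on $\widetilde S$. It preserves $\mathfrak m\widetilde S$. In characteristic zero a derivation that preserves an ideal preserves its radical, so $\xi_j\mathfrak n\subset\mathfrak n$. Let $c_j\in\mathbb C$ be the class of $\rho_j$ modulo $\mathfrak n$, and put
$$\xi=\sum_jc_j\xi_j\in\Theta_p .$$

*Step 1: for all $k\ge0$ and $b\ge1$, the operator $\xi-k$ is nilpotent on $M_k/\mathfrak m^bM_k$, where $M_k=I_k/I_{k+1}$.*

The module $M_k$ embeds in $L_k=I^kR_I/I^{k+1}R_I$, which is a one-dimensional vector space over the fraction field of $S$. The $\xi_j$ act on $L_k$ and satisfy the Leibniz rule. Equation (4.1) says that $\sum_j\rho_j\,\xi_j(s)=ks$ for all $s\in L_k$. Hence
$$(\xi-k)s=\sum_j(c_j-\rho_j)\,\xi_j(s),\qquad c_j-\rho_j\in\mathfrak n.\tag{4.4}$$

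Let $\widetilde M_k=\widetilde S\cdot M_k\subset L_k$. By the Leibniz rule, each $\xi_j$ preserves $\mathfrak n^a\widetilde M_k$ for all $a\geq 0$. By (4.4), $\xi-k$ maps $\mathfrak n^a\widetilde M_k$ into $\mathfrak n^{a+1}\widetilde M_k$. It also preserves $M_k$, so
$$(\xi-k)^aM_k\subset M_k\cap\mathfrak n^a\widetilde M_k.$$
The $R$-module $\widetilde M_k$ is finite, and a power of $\mathfrak n$ lies in $\mathfrak m\widetilde S$. By the Artin–Rees lemma, the right side lies in $\mathfrak m^bM_k$ for large $a$.

*Step 2: normality.* Filter the finite-dimensional algebra $R/\mathfrak m^b$ by the images of the $I_k$. By Lemma 4.1 this filtration reaches zero. Its $k$-th graded piece is a quotient of $M_k/\mathfrak m^bM_k$, so the only eigenvalue of $\xi$ on it is $k$. Consequently the generalized $0$-eigenspace $C_b$ of $\xi$ on $R/\mathfrak m^b$ maps isomorphically onto the $0$-th graded piece $S/\mathfrak m^bS$.

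The semisimple part of $\xi$ on $R/\mathfrak m^b$ is a derivation with kernel $C_b$. These derivations are compatible as $b$ varies, so they define a derivation $\delta$ of $\widehat R$. Passing to the limit, the quotient map restricts to a ring isomorphism
$$\ker\delta\;\xrightarrow{\ \sim\ }\;\widehat S.$$

The ring $\ker\delta$ is a normal domain. Indeed, let $f,g\in\ker\delta$ with $f/g$ integral over $\ker\delta$. Then $f/g\in\widehat R$ because $\widehat R$ is normal, and $\delta(f/g)=0$. So $\widehat S$ is normal, and therefore $S$ is normal. ∎

**Lemma 4.3.** *An Euler field $\theta$ along $E$ vanishes at $p$, and its flow $\varphi_t$ satisfies $\varphi_{2\pi i}=\mathrm{id}$ as a germ. Thus $e^{is}\mapsto\varphi_{is}$ is a circle action on $(X,p)$.*

*Proof.* By (4.3), $(\theta-k)I_k\subset I_{k+1}$ for all $k\ge0$. In particular $\theta R\subset I$, so $\theta(p)=0$. Hence for each compact set of times the flow is defined on a neighbourhood of $p$.

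Fix $b$, and choose $k$ with $I_k\subset\mathfrak m^b$. Then $\theta(\theta-1)\cdots(\theta-k+1)$ annihilates $R/\mathfrak m^b$. So $\theta$ is diagonalizable there with integer eigenvalues, and $\varphi_{2\pi i}^*=\exp(2\pi i\theta)$ is the identity on $R/\mathfrak m^b$. This holds for all $b$. ∎

## 5. The torus action, and the proof of Theorem C

In this section and the next, we assume condition (2) of Theorem B at $p$. Let $D_1,\dots,D_r$ be the branches of $D$ at $p$, and put $v_i=\operatorname{ord}_{D_i}$.

A compact torus $K$ acting on the germ $(X,p)$ has arbitrarily small invariant neighbourhoods, so we can average germs over $K$. In particular each $f\in R$ has Fourier components $f_m\in R$, indexed by the characters $m$ of $K$. Modulo $\mathfrak m^b$, these are the components of $f$ in the weight decomposition of $R/\mathfrak m^b$. Since ideals are $\mathfrak m$-adically closed, *every $K$-stable ideal is generated by weight vectors*.

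**Proposition 5.1.** *There are commuting Euler fields $\theta_i$ along the $D_i$, generating an action of $K=(S^1)^r$ on the germ, with the following properties.*

1. *The ideal $\mathfrak m$ has a minimal system of generators $y_1,\dots,y_a,z_1,\dots,z_q$, where each $y_k$ has weight $0$ and $z_l$ has weight $w_l=(w_{l1},\dots,w_{lr})\in\mathbb Z_{\ge0}^r\setminus\{0\}$.*
2. *The ideal of $D_i$ is generated by the $z_l$ with $w_{li}>0$.*
3. *The module $\Theta_p$ has a $K$-invariant basis $\xi_1,\dots,\xi_n$ such that $\xi_1,\dots,\xi_d$ is a basis of $\mathfrak t=\sum_i\mathbb C\theta_i$.*

*Proof.* Suppose commuting Euler fields $\theta_1,\dots,\theta_{i-1}$ have been chosen. By Lemma 4.3 they generate an action of $(S^1)^{i-1}$, which preserves every branch. Take an Euler field along $D_i$, which exists by Proposition 4.2. Its translates are again Euler fields along $D_i$, and by (4.2) so is their average $\theta_i$. This average commutes with $\theta_1,\dots,\theta_{i-1}$.

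If $f\neq0$ has weight $m$, that is, $\theta_if=m_if$ for all $i$, then (4.3) gives
$$m_i=v_i(f)\ge0.\tag{5.1}$$
Lifting a basis of weight vectors of $\mathfrak m/\mathfrak m^2$ to weight vectors in $\mathfrak m$ proves (1).

By (5.1), the ideal of $D_i$ is generated by weight vectors with $m_i>0$. Such a vector lifts to a power series in $y,z$ of the same weight. Each monomial of this series involves some $z_l$ with $w_{li}>0$. Conversely, these $z_l$ vanish on $D_i$ by (5.1). This proves (2).

By (4.3), $K$ acts trivially on $\Theta_p/\mathfrak m\Theta_p$. So averaging a basis gives an invariant basis. To finish (3), it suffices to show that $\mathfrak t\to\Theta_p/\mathfrak m\Theta_p$ is injective.

The ideal $\mathfrak a=(z_1,\dots,z_q)$ is the sum of the ideals of the $D_i$, so it is $\Theta_p$-stable. The $z_l$ form a basis of $\mathfrak a/\mathfrak m\mathfrak a$, which is a subspace of $\mathfrak m/\mathfrak m^2$. Therefore
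$$\text{on }\mathfrak a/\mathfrak m\mathfrak a,\quad \mathfrak m\Theta_p\text{ acts by zero and }\mathfrak t\text{ acts diagonally and faithfully.}\tag{5.2}$$
Faithfulness holds because an element of $\mathfrak t$ that kills all $z_l$ kills all the generators of $\mathfrak m$. Injectivity follows. ∎

**Proof of Theorem C.** By Lemma 3.1, Proposition 5.1 applies at every point. Since $X$ is smooth, $(y,z)$ is a coordinate system. Each $D_i$ is a hypersurface whose ideal is generated by some of the coordinates, so it is a coordinate hyperplane. ∎

## 6. The structure theorem

We continue to assume condition (2) of Theorem B, and keep the notation of Proposition 5.1.

### 6.1. A conical model

The functions $(y,z)$ embed the germ $K$-equivariantly in $\mathbb C^a\times\mathbb C^q$. Only finitely many monomials in $z$ have a given weight, so every weight vector in $\mathbb C\{y,z\}$ is a polynomial in $z$.

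The ideal of $X$ is generated by finitely many weight vectors. For a small open neighbourhood $V$ of $0\in\mathbb C^a$, they define a closed subspace of $V\times\mathbb C^q$. From now on $X$ denotes this subspace. It is stable under the action
$$t\cdot(y,z)=(y,t^{w_1}z_1,\dots,t^{w_q}z_q)$$
of the multiplicative monoid $\mathbb C^r$. Let $T$ be the image of $(\mathbb C^*)^r$ in $GL_q(\mathbb C)$. It acts faithfully on $X$, has Lie algebra $\mathfrak t$, and has dimension $d$.

Define $D_i\subset X$ by the equations in Proposition 5.1(2). It is the fixed locus of the $i$-th factor $\mathbb C^*$. Put $D=\bigcup_iD_i$ and $D_J=\bigcap_{i\in J}D_i$, with $D_\emptyset=X$.

The element of $\mathbb C^r$ with entries $0$ on $J$ and $1$ elsewhere retracts $X$ onto $D_J$. A retract of a normal domain is normal, so $D_J$ is normal at $p$. In particular we have the retraction
$$\pi:X\to Y:=D_1\cap\dots\cap D_r,\qquad(y,z)\mapsto(y,0).$$

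The germs $\xi_j(y_k)$ and $\xi_j(z_l)$ have weights $0$ and $w_l$. So, for small $V$, each $\xi_j$ extends to a $T$-invariant vector field on $X$ that is polynomial in $z$. It projects under $\pi$ to its own restriction $\bar\xi_j$ to $Y$. Note that $\bar\xi_1=\dots=\bar\xi_d=0$.

We have $(s,\dots,s)\cdot x\to\pi(x)$ as $s\to0$. So any $T$-invariant local property that holds near $p$ holds on all of $X$ after shrinking $V$. We may thus assume that:

- $X$ has pure dimension $n$, and all $D_J$ are normal;
- the $D_i$ are divisors without common components;
- $\theta_i$ is an Euler field along $D_i$;
- $\xi_1,\dots,\xi_n$ is a frame of $\Theta$ on $X$.

We may also assume that $Y$ is connected. Each $D_J$ contracts onto $Y$, so it is connected, and hence irreducible. Put $e=\dim Y$.

**Proposition 6.1.** *The map $\pi$ has the properties in Theorem B(3), and the non-toroidal locus is $\pi^{-1}(Y_{\rm sing})$.*

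### 6.2. Proof of Proposition 6.1

Let $Y^\circ$ be the set of smooth points of $Y$ at which the $\bar\xi_j$ span the tangent space. Put $Z=Y\setminus Y^\circ$ and $N=\pi^{-1}(Z)$. Both are closed analytic subsets.

*Step 1: $N\subset X$ and $Z\subset Y$ have codimension at least two.*

Since $X$ is irreducible and $\pi$ is surjective, $\pi$ is a submersion at some point of $X_{\rm reg}\setminus D$ lying over $Y_{\rm reg}$. The $\xi_j$ span the tangent space of $X$ there. So $Z\neq Y$.

The local flows of the $\xi_j$ preserve $Y$ and $\Theta$, so they preserve $Z$. They commute with $\pi$, so they preserve $N$. This has the following consequence.

> $(*)$ If $x$ is a smooth point of $D_J$ and the $\xi_j(x)$ span $T_xD_J$, then $x\notin N$.

Indeed, otherwise $N$ contains a neighbourhood of $x$ in $D_J$. It then contains the irreducible space $D_J$, and hence $Y$, which contradicts $Z\ne Y$.

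Taking $J=\emptyset$ shows that $N\subset X_{\rm sing}\cup D$. No $D_i$ lies in $N$, because $D_i\supset Y$. So $N$ has codimension at least two.

If $Z$ had a divisorial component, then near a general point $u$ of it, $Z$ would be defined in the normal space $Y$ by one equation. Then $N$ would be defined near $u\in X$ by one equation, which is impossible.

*Step 2: $\pi$ is equivariantly locally trivial over $Y^\circ$.*

Let $u\in Y^\circ$, and let $F=\pi^{-1}(u)$ with its reduced structure. This is a closed algebraic subset of $\mathbb C^q$. Choose $\eta_1,\dots,\eta_e$ among the $\xi_j$ whose values form a basis of $T_uY$, and put
$$\Phi_s=\exp(s_1\eta_1)\circ\dots\circ\exp(s_e\eta_e).$$
For $s$ in a small ball $B\subset\mathbb C^e$, the maps $\Phi_s^{\pm1}$ are defined near $u$ in $X$. By $T$-invariance they are defined on the whole preimage of a neighbourhood of $u$ in $Y$.

The map $s\mapsto\Phi_s(u)$ identifies $B$ with a neighbourhood of $u$ in $Y$. Hence
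$$B\times F\to\pi^{-1}(B),\qquad(s,x)\mapsto\Phi_s(x)$$
is a $T$-equivariant isomorphism over $B$. It takes $B\times F_i$ onto $D_i\cap\pi^{-1}(B)$, where $F_i=F\cap D_i$.

In particular $F$ is normal of dimension $n-e$, and the $F_i$ are divisors in $F$. Since $F$ contracts to $u$, it is irreducible. The ring $\mathbb C[F]$ is graded by the characters of $T$. Its graded pieces are finite-dimensional, and its degree-zero part is $\mathbb C$.

*Step 3: $F$ is a toric variety with torus $T$ and boundary $\bigcup_iF_i$.*

Put $U=F_{\rm reg}\setminus\bigcup_iF_i$. Let $f\ne0$ be a $T$-invariant regular function on $U$. Applying (4.3) on $B\times F$ shows that $f$ has order zero along every component of every $F_i$. By normality $f$ is regular on $F$, and so it is constant. Thus
$$\mathbb C[U]^T=\mathbb C.\tag{6.1}$$

Let $\mathfrak g$ be the space of constant linear combinations of the $\xi_j$ that vanish at $u$. It has dimension $n-e$. Its elements restrict to $T$-invariant algebraic vector fields on $F$, and a basis of $\mathfrak g$ is a frame of the tangent bundle of $U$. Any $T$-invariant algebraic vector field on $F$ has $T$-invariant coefficients in this frame. By (6.1), it lies in $\mathfrak g$.

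Let $G$ be the identity component of the automorphism group of the graded algebra $\mathbb C[F]$. This algebra is generated by finitely many finite-dimensional graded pieces, so $G$ is a linear algebraic group. Its Lie algebra is the space of degree-zero derivations, which is $\mathfrak g$.

The group $G$ contains $T$ and centralizes it. So it preserves the fixed loci $F_i$, and hence $U$. All its orbits in the connected variety $U$ are open, and $\dim G=\dim U$. Therefore $U\cong G/\Gamma$ with $\Gamma$ finite. In particular $U$ is affine.

The subgroup $T$ has finite stabilizers on $U$. So all its orbits have dimension $d$, and they are all closed in $U$. On an affine variety, invariant functions separate closed orbits of a torus. By (6.1), $U$ is a single $T$-orbit.

An element of $T$ fixing a point of $U$ acts trivially on $F$. It then acts trivially on $\pi^{-1}(B)$, and so on $X$. Hence $U\cong T$, the variety $F$ is toric, and
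$$d=n-e.$$
The toric boundary $F\setminus U$ has pure codimension one, so it equals $\bigcup_iF_i$.

*Step 4: the base and the connection.*

The $e$ vector fields $\bar\xi_{d+1},\dots,\bar\xi_n$ form a frame of $T_Y$ on $Y^\circ$. Since $T_Y$ is reflexive and $Z$ has codimension at least two, they form a frame on $Y$. Hence $T_Y$ is free, $Y^\circ=Y_{\rm reg}$, and $N=\pi^{-1}(Y_{\rm sing})$.

By Steps 2 and 3, $P=\pi^{-1}(Y_{\rm reg})\setminus D$ is a principal $T$-bundle over the connected manifold $Y_{\rm reg}$. Every equivariant automorphism of $F$ is given by an element of $T$. So over $Y_{\rm reg}$ the pair is $P\times^T(F,\partial F)$. The invariant fields $\xi_{d+1},\dots,\xi_n$ span the horizontal distribution of a holomorphic connection on $P$.

*Step 5: the non-toroidal locus.*

The pair is toroidal outside $N$. Conversely, suppose it is toroidal at $x$, and let $J=\{i:x\in D_i\}$. The $D_i$ with $i\in J$ are normal, so they are the branches at $x$. In a toric model, $D_J$ is therefore locally the orbit of $x$. So $D_J$ is smooth at $x$, and logarithmic vector fields span its tangent space. By $(*)$, $x\notin N$. ∎

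### 6.3. Proof of Theorem B

**Lemma 6.2.** *In the model above, $N\cap D$ has codimension at least three in $X$.*

*Proof.* Otherwise $N\cap D$ has an irreducible component $W$ of dimension $n-2$, say $W\subset D_1$. Let $x\in W$ be general. Then $W$ is smooth at $x$, and so is the normal space $D_1$. Moreover, every $D_i$ through $x$ contains $W$.

Let $J=\{i:x\in D_i\}$. The irreducible space $D_J$ satisfies $W\subset D_J\subset D_1$. So it equals $W$ or $D_1$, and it is smooth at $x$.

Condition (2) holds at $x$, since $\Theta$ is free and there is an Euler field along each $D_i$. Apply Proposition 6.1 to the germ at $x$. The base of the resulting fibration is the smooth germ $(D_J,x)$, so the pair is toroidal at $x$. This contradicts $x\in N$. ∎

We can now prove the equivalences.

**(1)⇒(2)** is Lemma 3.1.

**(2)⇒(3)** and the final assertions of the theorem are §6.1 and Proposition 6.1.

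**(2)⇒(1).** By Lemma 6.2, outside a subset of codimension at least two in $D$, the space $D$ is locally a toric boundary. So it is seminormal in codimension one.

**(3)⇒(2).** Over $Y_{\rm reg}$, a basis of $\operatorname{Lie}T$ together with the horizontal lifts of a frame of $T_Y$ forms a frame of $\Theta$. By reflexivity it extends to a frame on $X$. Along each boundary component, the primitive generator of the corresponding ray gives an element of $\operatorname{Lie}T$ that is an Euler field. By (4.2), the dual frame has constant residues on each component of $D$. So all residues are weakly holomorphic. ∎

## 7. The toroidality criterion

### 7.1. Proof of Theorem A

Toroidal pairs satisfy (a), (b) and (c).

Conversely, assume (a) and (b), and let $N$ be the non-toroidal locus. By Theorem B, $N$ is analytic of codimension at least two.

Let $p\in N$, and take the model $\pi:X\to Y$ at $p$. Then $Y$ is singular at $p$ and $T_Y$ is free. By (Q4), the germ of $Y_{\rm sing}$ at $p$ has a component $W$ of codimension two in $Y$.

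Choose $g_1,g_2\in\mathcal O_{Y,p}$ that vanish on $Y_{\rm sing}$ and whose common zero set has codimension two. Near a general point $u\in W$, this zero set equals $Y_{\rm sing}$. So near $u\in X$, the set $N$ is defined by the two equations $\pi^*g_1=\pi^*g_2=0$, and $\dim_uN\ge n-2$. Such points $u$ accumulate at $p$, so $\dim_pN=n-2$.

Thus $N$ is empty or of pure codimension two. By Lemma 6.2, no component of $N$ lies in $D$. Hence $N$ is the closure of $N\setminus D=\operatorname{Sing}(X\setminus D)$. If (c) holds as well, this set has codimension at least three, and so it is empty. ∎

### 7.2. Consequences

**Corollary 7.1.** *Assume* (a) *and* (b).

1. *If $\dim X=2$, then $(X,D)$ is toroidal at every point of $D$.*
2. *If $(X,D)$ is algebraic and, in codimension two, $X\setminus D$ is lc or a local complete intersection, then $(X,D)$ is toroidal.*
3. *If* (c) *holds and $D$ is smooth in codimension one, then $X$ and $D$ are smooth.*

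*Proof.* Part (1) is Lemma 6.2. In (2), condition (c) follows from the results of [Dru, GK, Käl] recalled in §1.1.

For (3), consider a toric model at a point. If its cone had dimension at least two, it would have a two-dimensional face, and $D$ would be singular in codimension one. So the cone is zero or a ray, and $X$ and $D$ are smooth. ∎

**Bergner's theorem is a special case.** Assume that $\Theta$ is locally free.

- *Closed forms.* A closed logarithmic form has constant residue on each branch. If such forms generate, Theorem B gives (b). On $X\setminus D$, a local frame can be chosen among the closed generators. Its dual frame commutes, so (Q5) gives (c).
- *Lc pairs.* If $(X,\Delta)$ is lc, then $D=\lfloor\Delta\rfloor$ has normal crossings in codimension one [Kol, 2.31–2.32]. This gives (b), and [Dru, GK] give (c).
- *Dlt pairs.* If $(X,\Delta)$ is dlt, then $(X,D)$ is toroidal by the previous case. Each boundary stratum is an lc centre, so the pair is snc at its general point. A toroidal pair is locally trivial along each stratum, so $X$ is smooth and $D$ has normal crossings. The components of $D$ are normal for a dlt pair, so $D$ is snc.

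## 8. Complete varieties: proof of Theorem D

Let $G=\operatorname{Aut}^0(X,D)$. It is a connected algebraic group with Lie algebra $\mathfrak g=H^0(X,\Theta)$ [MO]. Any basis of $\mathfrak g$ is a frame of $\Theta$. Hence $U=X_{\rm reg}\setminus D$ is a single orbit $G/\Gamma$, with $\Gamma$ finite.

*The group $G$ is commutative.* Let $D_i$ be an irreducible component of $D$. By Lemma 3.1, the residues of the dual frame are holomorphic on the normalization of $D_i$. This normalization is compact and connected, so they are constant. By (4.2) there is an Euler field $\theta_i\in\mathfrak g$ along $D_i$.

For $\zeta\in\mathfrak g$, the bracket $[\theta_i,\zeta]$ has constant coefficients in the frame. They vanish on $D_i$ by (4.3). So $\theta_i$ is central in $\mathfrak g$.

Let $c$ be a matrix coefficient of the adjoint representation of $G$. It is invariant under translation by $\exp(\mathbb C\theta_i)$ for each $i$. The elementary symmetric polynomials in the functions $g\mapsto c(g\gamma)$, for $\gamma\in\Gamma$, therefore descend to regular functions on $U$ that are killed by all $\theta_i$.

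By (4.3) these functions have no poles along $D$. So they extend to $X$ and are constant. Thus $c$ takes finitely many values, and since $G$ is connected, $c$ is constant. The adjoint representation is therefore trivial, and $G$ is commutative.

*The pair is toroidal.* By (Q5), $X\setminus D$ is smooth. So $(X,D)$ is toroidal by Theorem A. Since $G$ is commutative and acts faithfully, $\Gamma$ is trivial and $X\setminus D\cong G$.

*The group $G$ is semi-abelian.* By Chevalley's structure theorem, it suffices to show that $G$ contains no subgroup $\mathbb G_a$. Suppose that $0\neq\zeta\in\mathfrak g$ generates one. By Borel's fixed point theorem, this subgroup fixes a point $p$. Then $\zeta$ acts nilpotently on $\mathfrak m/\mathfrak m^2$ at $p$.

Take the local basis $\xi_1,\dots,\xi_n$ of Proposition 5.1 at $p$. The fields $\xi_1,\dots,\xi_d$ vanish at $p$. Since the pair is toroidal, $Y$ is smooth at $p$, so the values of $\xi_{d+1},\dots,\xi_n$ at $p$ are linearly independent. As $\zeta(p)=0$, we get
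$$\zeta\equiv\tau\pmod{\mathfrak m\Theta_p}\qquad\text{for some }\tau\in\mathfrak t.$$
Here $\tau\ne0$, because $\zeta$ is part of a global frame. By (5.2), $\zeta$ has a nonzero eigenvalue on $\mathfrak a/\mathfrak m\mathfrak a\subset\mathfrak m/\mathfrak m^2$. This contradicts nilpotence. ∎
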